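\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Generic regularity for supercritical obstacle problems]{Generic regularity for supercritical parabolic obstacle problems up to dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the obstacle problem for $\p_t+L$ in $\R^n$, where $L$ is an integro-differential operator of order $2s<1$, for instance $(-\Delta)^s$. Ros-Oton and Torres-Latorre showed that, at almost every time, the singular points of the free boundary form a set of dimension at most $n-2+2s$.

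For smooth kernels and obstacles we lower this bound to $n-9+2s$. In dimensions $n\le 8$, the free boundary is a $C^\infty$ hypersurface at almost every time. In every dimension, the set of singular times has Hausdorff dimension at most $(n-1)/(8-2s)$.

The proof rests on the following principle: if a smooth family of bi-Lipschitz maps preserves the free boundary up to an error $\eps$, then the free boundary is smooth along that family up to an error $\eps^2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singularities of the free boundary in the problem
\begin{equation}\label{eq:problem}
\left\{
\begin{array}{rclll}
\min\{\p_tu+Lu,\,u-\varphi\} & = & 0 & \text{in} & \R^n\times(0,T)\\
u(\cdot,0) & = & \varphi & \text{in} & \R^n,
\end{array}\right.
\end{equation}
where
\begin{equation}\label{eq:operator}
Lu(x)=\int_{\R^n}\big(u(x)-u(x+y)\big)K(y)\dd y .
\end{equation}
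We take the kernel to be even, elliptic and smooth away from the origin:
\begin{equation}\label{eq:kernel}
K(y)=K(-y)\ge\lambda|y|^{-n-2s},\qquad |D^jK(y)|\le\Lambda_j|y|^{-n-2s-j}\quad\text{for all }j\ge0,
\end{equation}
with $\lambda>0$. The model case is the fractional Laplacian, but $K$ need not be homogeneous. We always assume $s\in(0,\frac12)$. This is the \emph{supercritical} range, in which $\p_t$ has higher order than $L$.

Problem \eqref{eq:problem} describes the price of an American option on $n$ assets that move by jumps \cite{CT04,CF13}. The contact set $\{u=\varphi\}$ is the region where the option should be exercised. It shrinks as $t$ grows, and it may split or disappear, so the free boundary $\p\{u>\varphi\}$ cannot be smooth at all times. The basic question is how often singularities occur.

\subsection{The local case}
Schaeffer \cite{Sch74} conjectured that free boundaries in the classical obstacle problem are generically smooth. For monotone one-parameter families of solutions, smoothness for almost every parameter was proved by Monneau \cite{Mon03} in the plane, by Figalli, Ros-Oton and Serra \cite{FRS20} for $n\le4$, and by Kim \cite{Kim26} for $n=5$.

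In parabolic problems the parameter is time. For the Stefan problem, the free boundary is smooth at almost every time if $n\le3$ \cite{FRS24} or $n=4$ \cite{Col25}. For the thin obstacle problem and its parabolic version, see \cite{FR21,FT23,CCT26}; there the results reach ambient dimension four. All these works rely on monotonicity formulas.

\subsection{The nonlocal case}
For the elliptic obstacle problem with $L=(-\Delta)^s$, generic regularity was studied in \cite{FR21,CC24} through the extension problem. General kernels have no such extension, and the corresponding question appears as Open question 4.6 in \cite{FR24}.

The study of \eqref{eq:problem} started with Caffarelli and Figalli \cite{CF13}. For $s\ge\frac12$, the free boundary near regular points is treated in \cite{BFR18,FRS23,Kuk22}. For $s<\frac12$, Ros-Oton and Torres-Latorre \cite{RT24} proved that $u$ is $C^{1,1}$ and that the whole free boundary is a $C^{1,\alpha}$ graph $\{t=\Gamma(x)\}$. A free boundary point is \emph{singular} if $\nabla\Gamma$ vanishes there, and \emph{regular} otherwise. We write
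\[
\Sigma_t=\{x:\Gamma(x)=t,\ \nabla\Gamma(x)=0\},\qquad S=\{t\in(0,T):\Sigma_t\neq\emptyset\}.
\]
They also showed that $\dim_{\mathcal H}\Sigma_t\le n-2+2s$ for almost every $t$. This excludes singular points only when $n=1$.

The singular times are the critical values of $\Gamma$, and Sard's theorem would apply if $\Gamma$ were of class $C^n$. However, a formal computation shows that even at a nondegenerate critical point $\Gamma$ contains a non-polynomial term of order $|x|^{4-2s}$. So one should not expect the regularity of $\Gamma$ alone to lead beyond $n=3$.

\subsection{Main results}
We prove generic regularity up to dimension eight.

\begin{thm}\label{thm:1.1}
Let $s\in(0,\frac12)$, let $L$ satisfy \eqref{eq:operator} and \eqref{eq:kernel}, and let $u$ solve \eqref{eq:problem} with $\varphi\in C^\infty_c(\R^n)$. Assume that $n\le8$.

Then, for almost every $t\in(0,T)$, we have $\Sigma_t=\emptyset$, and the free boundary $\p\{u(\cdot,t)>\varphi\}$ is a (possibly empty) $C^\infty$ hypersurface of $\R^n$.
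\end{thm}

No genericity is assumed on the obstacle. Theorem \ref{thm:1.1} follows from estimates that hold in every dimension.

\begin{thm}\label{thm:1.2}
Let $s\in(0,\frac12)$, let $L$ satisfy \eqref{eq:operator} and \eqref{eq:kernel}, and let $u$ solve \eqref{eq:problem} with $\varphi\in C^\infty_c(\R^n)$, $n\ge1$. Then:
\begin{itemize}
\item The set of singular times satisfies
\[
\dim_{\mathcal H}S\le\frac{n-1}{8-2s}.
\]
\item For almost every $t\in(0,T)$, either $\Sigma_t=\emptyset$ or
\[
\dim_{\mathcal H}\Sigma_t\le n-9+2s .
\]
\item Near any regular point, the time slices of the free boundary are $C^\infty$.
\end{itemize}
\end{thm}

The main new tool is Proposition \ref{prop:key}. Let $\Phi_\sigma$ be a family of bi-Lipschitz maps that depends smoothly on a parameter $\sigma$. If $\Gamma\circ\Phi_\sigma-\Gamma$ has size $\eps$ in a H\"older norm, then $\Gamma(\Phi_\sigma(z))$ differs by $O(\eps^2)$ from a $C^\infty$ function of $\sigma$. The square reflects a familiar fact about optimal stopping: a stopping region that is wrong by $\eps$ costs only $\eps^2$.

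Near a singular point, at scale $r$, we construct families that move along the singular set and have $\eps\approx r^{4-s}$. Along them $\Gamma$ is smooth up to an error $r^{8-2s}$, and Yomdin's quantitative Sard theorem \cite{Yom83} applies. The maps must absorb the rough part of $\Gamma$, which is why we allow them to be merely Lipschitz in $x$. No monotonicity formula is used.

The idea of comparing the dimension of the singular set with the separation of singular times is that of \cite{FRS20}. Sard's theorem is applied to a melting time in \cite{CCT26}, at points where the solution has expansions of high order.

\begin{obs}
Our results fall short of generic regularity in all dimensions. We do not know whether Theorem \ref{thm:1.1} holds for $n\ge9$, and we do not claim that the exponents in Theorem \ref{thm:1.2} are sharp. The number $8=2\cdot4$ appears because we normalize the Taylor expansion of $\Gamma$ up to degree three. Note also that we need smooth data, whereas \cite{RT24} allows measurable kernels.
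\end{obs}

\subsection{Plan of the paper}
Section \ref{sect:prelim} collects the results of \cite{RT24} that we need and three auxiliary facts. Section \ref{sect:deform} contains the deformation estimate. In Section \ref{sect:reg} we use it to prove smoothness at regular points and expansions at singular points. Section \ref{sect:sing} treats the singular set and proves the main theorems. An estimate for a linear problem is deferred to Appendix \ref{sect:app}.

\section{Preliminaries}\label{sect:prelim}

From now on, $s$, $L$, $\varphi$ and $u$ are as in Theorem \ref{thm:1.2}. We set
\[
v=u-\varphi,\qquad w=\p_tv,\qquad f=-L\varphi,\qquad G=-Lu=f-Lv .
\]
The function $f$ is smooth, with bounded derivatives.

We write $Q_r=[-r,r]^d$ for cubes of any dimension $d$, and $[F]_\theta$ for the $C^\theta$ seminorm. We say that $F=O_j(\eps)$ in $Q_r$ if
\[
\sum_{i=0}^j r^i\|D^iF\|_{L^\infty(Q_r)}\le C\eps .
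\]
We fix $\chi\in C_c^\infty((-\frac12,\frac12)^n)$ with $0\le\chi\le1$ and $\chi=1$ in $Q_{1/4}$, and put $\chi_r(x)=\chi(x/r)$. We will often use that
\begin{equation}\label{eq:interp}
[F]_\theta\le2\|F\|_{L^\infty}^{1-\theta}\Lip(F)^\theta .
\end{equation}
In particular, $[\chi_rF]_\theta\le C\eps r^{-\theta}$ whenever $F=O_1(\eps)$ in $Q_{r/2}$.

\subsection{The local setting}
The following statement combines Theorems 1.1 and 1.2, Lemma 2.3 and Propositions 3.2 and 5.5 of \cite{RT24}.

\begin{thm}[\cite{RT24}]\label{thm:RT}
The solution $u$ is bounded and Lipschitz, and it belongs to $C^{1,1}(\R^n\times[t_0,T))$ for every $t_0>0$. Moreover, $w=G^+$, and $w>0$ in $\{v>0\}$.

Near each free boundary point with $0<t<T$ we have $\{v>0\}=\{t>\Gamma(x)\}$, where $\Gamma\in C^{1,\alpha}$ for some $\alpha>0$. The singular points are those where $\nabla\Gamma=0$.
\end{thm}

Fix a free boundary point $(x_*,t_*)$ with $0<t_*<T$. We claim that $v(\cdot,t_*)\not\equiv0$. Otherwise $v=0$ for $t\le t_*$, and so $L\varphi\ge0$. Since $\int L\varphi=0$, this forces $\varphi\equiv0$, and then there is no free boundary.

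We may therefore choose $t_-<t_*<t_+$ and a ball $U=B_{r_0}(x_*)$ as follows. The interval $I=[2t_--t_+,\,2t_+-t_-]$ is contained in $(0,T)$, we have $\Gamma\in C^{1,\alpha}(\overline U)$ and $t_-<\Gamma<t_+$ in $\overline U$, and
\begin{equation}\label{eq:wpos}
w\ge c>0\quad\text{in }B^*\times[t_-,t_+],\quad\text{for some ball $B^*$ disjoint from $U$.}
\end{equation}
We write $U'=B_{r_0/2}(x_*)$ and $U''=B_{r_0/4}(x_*)$. All constants may depend on these choices.

In $\R^n\times I$, the functions $v$ and $w$ are bounded and Lipschitz. As $2s<1$, it follows that $G$ is continuous and that $\p_tG=-Lw$ is bounded. The identity $w=G^+$ can be written as
\begin{equation}\label{eq:eqv}
(\p_t+L)v=f+G^- .
\end{equation}
The function $G$ is positive above the free boundary and nonpositive below it, so it vanishes on it. Hence, for $x\in U$ and $t\in I$,
\begin{gather}
0\le v(x,t)\le C(t-\Gamma(x))_+^2,\qquad 0\le G^-(x,t)\le C(\Gamma(x)-t)_+,\label{eq:growth}\\
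f(x)+\int_{\R^n}v(y,\Gamma(x))K(x-y)\dd y=0.\label{eq:fbc}
\end{gather}

\subsection{Basic tools}
The first tool is the quantitative Sard theorem for polynomials; see also \cite[Chapter 1]{YC04}.

\begin{thm}[\cite{Yom83}]\label{thm:yomdin}
Let $p$ be a polynomial of degree at most $N$ in $\R^d$, and let $\eps>0$. Then $p(Q_1\cap\{|\nabla p|\le\eps\})$ is covered by $C(N,d)$ intervals of length $\eps$.
\end{thm}

The second is Campanato's argument.

\begin{lem}\label{lem:campanato}
Let $j\in\{0,2\}$, and let $a>0$ not be an integer. Assume that for each $r\le r_1$ there is a polynomial $p_r$ of degree at most $N$ with $F=p_r+O_j(r^a)$ in $Q_r$.

Then there is a polynomial $p$ of degree less than $a$ such that $F=p+O_j(r^a)$ in $Q_r$ for all $r\le r_1$. The coefficients of $p$ and the new constant are controlled by the old constant, $a$, $N$, $r_1$ and $\|F\|_{L^\infty}$.
\end{lem}

\begin{proof}
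The coefficients of degree $i$ of $p_r-p_{r/2}$ are $O(r^{a-i})$. Sum this bound over dyadic scales. For $i<a$, the coefficients of $p_r$ converge with error $O(r^{a-i})$. For $i>a$, they are themselves $O(r^{a-i})$.
\end{proof}

The third is a covering lemma.

\begin{lem}\label{lem:cover}
Let $E\subset\R^n$ be bounded, and let $\eps>0$. Assume that for all $x\in E$ and $r\le r_1$, the set $E\cap B_r(x)$ lies within distance $Cr^{1+\eps}$ of an affine subspace of dimension at most $d$. Then, for all $\eta>0$ and $r<1$, the set $E$ is covered by $C_\eta r^{-d-\eta}$ balls of radius $r$ centered in $E$.
\end{lem}

\begin{proof}
Fix $\tau>0$ small. For all small $r$, the set $E\cap B_r(x)$ is covered by $C(n)\tau^{-d}\le\tau^{-d-\eta}$ balls of radius $\tau r$ centered in $E$. Now iterate.
\end{proof}

\section{Deformations of the contact set}\label{sect:deform}

This section contains the estimate on which the rest of the paper is based.

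\begin{defn}
A family of homeomorphisms $\Phi_\sigma$ of $\R^n$, indexed by $\sigma\in Q_1\subset\R^d$, is \emph{admissible} if $\Phi_\sigma=\id$ outside $U'$, the map $\sigma\mapsto\Phi_\sigma(x)$ is $C^\infty$ for every $x$, and
\[
\Lip(\Phi_\sigma^{-1})\le M_0,\qquad\Lip(\p_\sigma^\beta\Phi_\sigma)\le M_{|\beta|}\quad\text{for every multi-index }\beta .
\]
\end{defn}

In this section, constants may depend on $d$ and on the numbers $M_j$, but not otherwise on the family. In particular, they do not depend on the size of the set where $\Phi_\sigma\ne\id$. The functions $\Gamma\circ\Phi_\sigma-\Gamma\circ\Phi_{\sigma_0}$ vanish in $U\setminus U'$, and we extend them by zero to $\R^n$.

\begin{prop}\label{prop:key}
Let $\theta\in(s,\frac12)$, let $\Phi_\sigma$ be admissible, and let $z\in U'$ and $\sigma_0\in Q_1$. Then there is $H\in C^\infty(Q_1)$, with $\|H\|_{C^j(Q_1)}\le C_j$ for all $j$, such that
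\[
\big|\Gamma(\Phi_\sigma(z))-H(\sigma)\big|\le C\,\big[\Gamma\circ\Phi_\sigma-\Gamma\circ\Phi_{\sigma_0}\big]_\theta^2\qquad\text{for all }\sigma\in Q_1 .
\]
The constants do not depend on $z$ or $\sigma_0$.
\end{prop}

\begin{proof}
Replacing $\Phi_\sigma$ by $\Phi_\sigma\circ\Phi_{\sigma_0}^{-1}$ and $z$ by $\Phi_{\sigma_0}(z)$, we may assume that $\Phi_{\sigma_0}=\id$. Let $t_1=\Gamma(z)$.

\emph{Step 1. Two linear problems.} Set
\[
J_\sigma=|\det D\Phi_\sigma|,\qquad K_\sigma(x,y)=K(\Phi_\sigma(x)-\Phi_\sigma(y))\,J_\sigma(y).
\]
By \eqref{eq:kernel} and admissibility,
\begin{equation}\label{eq:Ksigma}
J_\sigma\ge c,\quad|\p_\sigma^\beta J_\sigma|\le C_\beta,\qquad K_\sigma\ge\frac{c}{|x-y|^{n+2s}},\quad|\p_\sigma^\beta K_\sigma|\le\frac{C_\beta}{|x-y|^{n+2s}} .
\end{equation}
For $\kappa\in(0,1)$ we define the bounded operator
\[
L^\kappa_\sigma g(x)=\int_{|x-y|>\kappa}\big(g(x)-g(y)\big)K_\sigma(x,y)\dd y .
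\]
No constant below depends on $\kappa$, which will tend to zero at the end. Since $2s<1$, every bounded Lipschitz function $g$ satisfies
\begin{gather}
|\p_\sigma^\beta L^\kappa_\sigma g|\le C_\beta\|g\|_{L^\infty}^{1-2s}\Lip(g)^{2s},\label{eq:Lbound}\\
\big|L^\kappa_\sigma(g\circ\Phi_\sigma)-(Lg)\circ\Phi_\sigma\big|\le C\kappa^{1-2s}\Lip(g).\label{eq:Lerror}
\end{gather}

We work in $\R^n\times[t_-,t_+]$, and we write
\[
\Omega=\{(x,t):x\in U,\ \Gamma(x)<t\le t_+\},\qquad \mathcal P=\p_t+L^\kappa_\sigma .
\]
The Dirichlet problem for $\mathcal P$ in $\Omega$ is a linear ordinary differential equation in $L^\infty$. The comparison principle holds: if $F$ is bounded and Lipschitz in $t$ for almost every $x$, with $\mathcal PF\le0$ a.e.\ in $\Omega$ and $F\le0$ outside $\Omega$, then $F\le0$. Indeed, $\p_tF^+\le C_\kappa\|F^+(\cdot,t)\|_{L^\infty}$, and Gronwall's lemma applies. Also, the minimum of two supersolutions is a supersolution.

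Let $v_\sigma$ and $w_\sigma$ solve
\[
\mathcal Pv_\sigma=f\circ\Phi_\sigma,\quad\mathcal Pw_\sigma=0\quad\text{in }\Omega,\qquad v_\sigma=v,\quad w_\sigma=w\quad\text{outside }\Omega .
\]
Then $w_\sigma\ge0$. The differences $W_\sigma=v_\sigma-v$ and $W_\sigma=w_\sigma-w$ vanish outside $\Omega$. By \eqref{eq:Lbound}, the functions $\mathcal PW_\sigma$ and all their $\sigma$-derivatives are bounded in $\Omega$. Lemma \ref{lem:linear} therefore gives
\begin{equation}\label{eq:L2}
\|\p_\sigma^\beta W_\sigma(\cdot,t_1)\|_{L^2(\R^n)}\le C_\beta .
\end{equation}

\emph{Step 2. Barriers at $(z,t_1)$.} These are adapted from \cite[Proposition 4.5]{RT24}. Let $\tau=\Gamma(\Phi_\sigma(z))-t_1$ and $\zeta(x,t)=t-t_1+A_0|x-z|$. Both $\Gamma$ and $\Gamma\circ\Phi_\sigma-\tau$ are Lipschitz in $U$ and equal to $t_1$ at $z$. So we can fix $A_0$ large enough that
\begin{equation}\label{eq:cone}
\zeta\ge|x-z|\quad\text{in }\ \Omega\ \cup\ \{x\in U,\ t>\Gamma(\Phi_\sigma(x))-\tau\}\ \cup\ \{x\notin U\}.
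\end{equation}
Let $h_\rho=\min\{4\zeta_+/\rho,\,2\}$. At points of $\Omega$ where $h_\rho<2$, estimate \eqref{eq:Lbound} gives
\[
\mathcal Ph_\rho\ge4\rho^{-1}-C\rho^{-2s}\ge\rho^{-1},
\]
provided that $\rho\le\rho_0$, for some small $\rho_0\le r_0$. Where $h_\rho=2$, the function attains its maximum, and $\mathcal Ph_\rho\ge0$.

Consequently, $b_*=\min\{t-t_-,\,(t_+-t_-)h_{\rho_0}\}$ satisfies
\begin{equation}\label{eq:bstar}
b_*\ge0,\qquad\mathcal Pb_*\ge c\quad\text{in }\Omega,\qquad b_*(x,t_1)\le C\min\{|x-z|,1\}.
\end{equation}
By comparison, $|W_\sigma|\le Cb_*$. Since $v$ and $w$ are Lipschitz and vanish at $(z,t_1)$,
\begin{equation}\label{eq:lin}
|v_\sigma(x,t_1)|+|w_\sigma(x,t_1)|\le C\min\{|x-z|,1\}.
\end{equation}

\emph{Step 3. The smooth function.} Define
\[
\mathcal A(\sigma)=f(\Phi_\sigma(z))+\int v_\sigma(y,t_1)K_\sigma(z,y)\dd y,\qquad\mathcal B(\sigma)=\int w_\sigma(y,t_1)K_\sigma(z,y)\dd y .
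\]
By \eqref{eq:wpos} and $w_\sigma\ge0$, we have $\mathcal B\ge c$.

For dyadic $\rho\le1$, let $I_\rho(\sigma)$ be the part of either integral that comes from $B_\rho(z)\setminus B_{\rho/2}(z)$. By \eqref{eq:lin}, $|I_\rho|\le C\rho^{1-2s}$. By \eqref{eq:Ksigma} and \eqref{eq:L2}, $\|I_\rho\|_{C^N}\le C_N\rho^{-n-1}$ for every $N$. Interpolating,
\[
\|I_\rho\|_{C^j}\le C_N\,\rho^{(1-2s)(1-j/N)-(n+1)j/N},
\]
which is summable in $\rho$ if $N$ is large compared with $j$. The part that comes from $\R^n\setminus B_1(z)$ is bounded in $C^j$ by \eqref{eq:Ksigma} and \eqref{eq:L2}. Hence
\[
H_\kappa=t_1-\mathcal A/\mathcal B\qquad\text{satisfies}\qquad\|H_\kappa\|_{C^j(Q_1)}\le C_j .
\]

\emph{Step 4. The error.} Fix $\sigma$, and let $\M>0$ be any upper bound for $[\Gamma\circ\Phi_\sigma-\Gamma]_\theta$. We claim that
\begin{equation}\label{eq:claim}
|\Gamma(\Phi_\sigma(z))-H_\kappa(\sigma)|\le C(\M^2+\kappa^{1-2s}).
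\end{equation}
Since $H_\kappa$ is bounded, we may assume that $\M$ is small. Put $m=\Gamma\circ\Phi_\sigma-\Gamma-\tau$ in $U$, so that $|m(x)|\le\M|x-z|^\theta$ and $|\tau|\le C\M$. Let
\[
\hat v(x,t)=v(\Phi_\sigma(x),t+\tau),\qquad E=\hat v-v_\sigma-\tau w_\sigma .
\]
From \eqref{eq:eqv}, \eqref{eq:growth}, \eqref{eq:Lerror} and $v\in C^{1,1}$ we obtain
\begin{equation}\label{eq:E}
\left\{\begin{array}{rcll}
|\mathcal PE|&\le&C(\Gamma+m-t)_++C\kappa^{1-2s}&\text{in }\Omega,\\
|E|=\hat v&\le&C(t-\Gamma-m)_+^2&\text{if }x\in U,\ t\le\Gamma(x),\\
|E|&\le&C\tau^2&\text{if }x\notin U .
\end{array}\right.
\end{equation}

Let $\rho$ range over the numbers $2^{-i}\rho_0$, $i\ge0$. Set $\mathcal R_\rho=B_\rho(z)\setminus B_{\rho/2}(z)$ for $\rho<\rho_0$, and $\mathcal R_{\rho_0}=\R^n\setminus B_{\rho_0/2}(z)$. Let $m_\rho=C_1\M\rho^\theta$, with $C_1$ so large that $|m|\le m_\rho$ in $U\cap\mathcal R_\rho$ and $|\tau|\le m_{\rho_0}$. Let $\overline\Gamma$ be a Lipschitz extension of $\Gamma|_U$ to $\R^n$, and define
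\[
k_\rho=1+\min\big\{(t-\overline\Gamma)_+/m_\rho,\,1\big\},\qquad b_\rho=\min\{h_\rho,k_\rho\}.
\]
In the layer $\Omega\cap\{t-\Gamma<m_\rho\}$ we have $\mathcal Pk_\rho\ge m_\rho^{-1}-Cm_\rho^{-2s}\ge(2m_\rho)^{-1}$, because $\M$ is small. In the rest of $\Omega$, the function $k_\rho$ attains its maximum, and $\mathcal Pk_\rho\ge0$. Therefore $\mathcal Pb_\rho\ge0$ in $\Omega$.

If $x\in\mathcal R_\rho$ and $(x,t)$ lies in the set in \eqref{eq:cone}, then $h_\rho=2$, and so $b_\rho=k_\rho\ge1$. At such points of the layer, moreover, $\mathcal Pb_\rho\ge(2m_\rho)^{-1}$. Together with \eqref{eq:bstar} and \eqref{eq:E}, this allows us to apply the comparison principle to $\pm E$, and we get
\[
|E|\le C\sum_\rho m_\rho^2\,b_\rho+C\kappa^{1-2s}b_* .
\]
At time $t_1$ we have $b_\rho\le C\min\{|x-z|/\rho,1\}$. Since $\theta>s$,
\begin{equation}\label{eq:Eint}
\int\frac{|E(y,t_1)|}{|y-z|^{n+2s}}\dd y\le C\M^2\sum_\rho\rho^{2\theta-2s}+C\kappa^{1-2s}\le C(\M^2+\kappa^{1-2s}).
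\end{equation}

Finally, we write \eqref{eq:fbc} at the point $\Phi_\sigma(z)$ and change variables:
\[
0=f(\Phi_\sigma(z))+\int\hat v(y,t_1)K_\sigma(z,y)\dd y=\mathcal A+\tau\mathcal B+\int E(y,t_1)K_\sigma(z,y)\dd y .
\]
As $\Gamma(\Phi_\sigma(z))-H_\kappa=\tau+\mathcal A/\mathcal B$ and $\mathcal B\ge c$, estimate \eqref{eq:Eint} gives \eqref{eq:claim}. Along a sequence $\kappa\to0$ the functions $H_\kappa$ converge in $C^\infty(Q_1)$, and we take $H$ to be the limit.
\end{proof}

We will mostly use the proposition in the following form.

\begin{cor}\label{cor:poly}
Let $\theta\in(s,\frac12)$, let $\Phi_\sigma$ be admissible, and let $z\in U'$. Set $g(\sigma)=\Gamma(\Phi_\sigma(z))$, and assume that
\[
\big[\p_{\sigma_i}(\Gamma\circ\Phi_\sigma)\big]_\theta\le\M\qquad\text{for all }\sigma\in Q_1,\ 1\le i\le d .
\]
Let $N\ge3$ and $\ell\in(0,1)$, and put $\eps=\M^2+\ell^N$. Then:
\begin{enumerate}
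\item[(i)] On each cube $Q'\subset Q_1$ of side $\ell$ there is a polynomial $p$ of degree less than $N$ such that
\[
|g-p|+\ell|\nabla(g-p)|+\ell^2|D^2(g-p)|\le C_N\eps .
\]
\item[(ii)] The critical values of $g$ are covered by $C_N\ell^{-d}$ intervals of length $\eps$.
\end{enumerate}
\end{cor}

\begin{proof}
For $\sigma_0\in Q'$, let $p_{\sigma_0}$ be the Taylor polynomial of degree $N-1$ at $\sigma_0$ of the function $H$ given by Proposition \ref{prop:key}. Then, in $Q'$,
\[
|g-p_{\sigma_0}|\le C\M^2|\sigma-\sigma_0|^2+C|\sigma-\sigma_0|^N\le C\eps\,\ell^{-2}|\sigma-\sigma_0|^2 .
\]
Let $p$ be any one of these polynomials. We have $|p-p_{\sigma_0}|\le C\eps$ in $Q'$, and hence $|D^j(p-p_{\sigma_0})|\le C\eps\ell^{-j}$. So, for every $\sigma_0\in Q'$, the function $g-p$ is within $C\eps\ell^{-2}|\sigma-\sigma_0|^2$ of an affine function of slope at most $C\eps/\ell$. This proves (i).

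At a critical point of $g$ in $Q'$ we have $|g-p|+\ell|\nabla p|\le C\eps$. We obtain (ii) by covering $Q_1$ with $C\ell^{-d}$ cubes and applying Theorem \ref{thm:yomdin} to each of them, after rescaling.
\end{proof}

\begin{obs}\label{obs:coord}
Let $\Theta$ be a smooth diffeomorphism from a neighbourhood of $0$ onto a subset of $U'$, and let $\gamma=\Gamma\circ\Theta$. Suppose that $\Phi_\sigma$ satisfies the conditions of admissibility with a small cube $Q_r$ in place of $U'$. Then $\Theta\circ\Phi_\sigma\circ\Theta^{-1}$, extended by the identity, is admissible, and H\"older seminorms change by a bounded factor. So Corollary \ref{cor:poly} applies to $\gamma$, with constants depending also on bounds for the derivatives of $\Theta^{\pm1}$.
\end{obs}

\section{Higher regularity of the free boundary}\label{sect:reg}

We begin with the simplest deformations, namely local translations.

\begin{prop}\label{prop:C11}
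The function $\Gamma$ is $C^{1,1}$ in a neighbourhood of $x_*$.
\end{prop}

\begin{proof}
Assume that $\Gamma\in C^{1,\alpha}(U)$, and fix $\theta\in(s,\frac12)$. Let $\Phi_\sigma(x)=x+c\psi(x)\sigma$, where $\psi\in C_c^\infty(U')$ equals $1$ in $U''$ and $c$ is small. The function $F=\Gamma\circ\Phi_\sigma-\Gamma$ satisfies
\[
|F(x)-F(y)|\le C\min\big\{|\sigma||x-y|^\alpha,\ |\sigma|^\alpha|x-y|\big\},
\]
and so $[F]_\theta\le C|\sigma|^{\min\{1,\,1+\alpha-\theta\}}$.

By Proposition \ref{prop:key}, for every $z\in U''$ the function $\Gamma(z+c\sigma)$ is within $C|\sigma|^{1+\alpha'}$ of an affine function of $\sigma$, where
\[
\alpha'=\min\{1,\,1+2\alpha-2\theta\}\ge\min\{1,2\alpha\}.
\]
Thus $\Gamma\in C^{1,\alpha'}$ near $x_*$. After finitely many such steps, each in a smaller ball, we reach $\alpha'=1$.
\end{proof}

From now on we take $U$ so small that $\Gamma\in C^{1,1}(\overline U)$.

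\subsection{Regular points}
At a regular point, we deform along approximate level sets of $\Gamma$.

\begin{prop}\label{prop:smooth}
If $\nabla\Gamma(x_*)\ne0$, then the level sets of $\Gamma$ are $C^\infty$ near $x_*$.
\end{prop}

\begin{proof}
Write $x=(\xi,x_n)$, with $\p_n\Gamma\ne0$. The level sets are graphs $x_n=\psi(\xi,t)$, with $\psi\in C^{1,1}$ and $\p_t\psi\ne0$. Let $a\in\{2,\frac52,3,\dots\}$, and suppose that $\psi(\cdot,t)\in C^a$ locally uniformly in $(\xi,t)$. For integer $a$ this means $C^{a-1,1}$, so it holds for $a=2$. It suffices to prove the same with $a+\frac34$ in place of $a$.

Fix $(\xi_0,t_0)$ and a small $r$, and work in the cube of half-side $r$ centered at $(\xi_0,t_0)$. For each $t$, let $\psi_1(\cdot,t)$ be the $L^2$ projection of $\psi(\cdot,t)$ onto the polynomials in $\xi$ of degree at most $\lceil a\rceil$. Then
\[
|\psi-\psi_1|+r|\p_\xi(\psi-\psi_1)|\le Cr^a .
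\]
Moreover, if $\psi_0$ is the affine part of $\psi$ at the center, then $r^{|\beta|}\p_\xi^\beta(\psi_1-\psi_0)=O_2(r^2)$ for all $\beta$. Hence $\Psi(\xi,t)=(\xi,\psi_1(\xi,t))$ is bi-Lipschitz. Since $\Gamma(\xi,\psi(\xi,t))=t$, the function $F=\Gamma\circ\Psi-t$ satisfies
\[
|F|+r|\p_\xi F|\le Cr^a,\qquad\Lip(\p_\xi F)\le C .
\]

Let $T_\sigma(\xi,t)=(\xi+cr\chi_r(\xi-\xi_0,t-t_0)\sigma,\,t)$, with $c$ small. The family $\Phi_\sigma=\Psi\circ T_\sigma\circ\Psi^{-1}$, extended by the identity, is admissible. The functions $\p_{\sigma_i}(\Gamma\circ\Phi_\sigma)$ are bounded by $Cr^a$ and have Lipschitz constant at most $Cr$. By \eqref{eq:interp}, Corollary \ref{cor:poly} applies with
\[
\M^2=Cr^{2+2(a-1)(1-\theta)}\le Cr^{a+1}.
\]
We take $z=\Psi(\xi_0,t_0)$, $\ell=r^\eta$ and $N\ge(a+1)/\eta$. We find that $F(\cdot,t_0)$ is a polynomial of degree less than $N$, up to an error $O(r^{a+1})$, in a cube of side $\rho=cr^{1+\eta}$ centered at $\xi_0$. By the mean value theorem,
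\[
\psi=\psi_1-F/\p_n\Gamma(z)+O(r^{a+1}).
\]
For small $\eta$, it follows that $\psi(\cdot,t_0)$ is a polynomial of bounded degree up to an error $O(\rho^{a+3/4})$ in that cube. This holds for all small $\rho$, locally uniformly in $(\xi_0,t_0)$. By Lemma \ref{lem:campanato}, $\psi(\cdot,t)\in C^{a+3/4}$ locally uniformly.
\end{proof}

\subsection{Expansions at singular points}
The next lemma says that $\Gamma$ is very regular in the directions in which it is nearly constant.

\begin{lem}\label{lem:tangential}
Let $\gamma=\Gamma\circ\Theta$ be as in Remark \ref{obs:coord}, and split the coordinates as $x=(x',\xi)$, where $x'$ may be absent. Let $\mu\ge2$, and assume that $\p_\xi\gamma=O_1(r^{\mu-1})$ in $Q_r$ for all small $r$.

Then, for each $\delta\in(2s,1)$, there is $N$ such that the following holds for all small $r$ and all $x'\in Q_r$. As a function of $\xi\in Q_r$,
\[
\gamma(x',\xi)=p(\xi)+O_2(r^{2\mu-\delta}),
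\]
where $p$ is a polynomial of degree at most $N$, depending on $r$ and $x'$.
\end{lem}

\begin{proof}
Take $\theta\in(s,\delta/2)$ and $\rho=r^{1-\eta}$. Let $\Phi_\sigma(x)=(x',\,\xi+c\rho\chi_\rho(x)\sigma)$, with $c$ small. Then $\p_\sigma(\gamma\circ\Phi_\sigma)=c\rho\chi_\rho\,(\p_\xi\gamma)\circ\Phi_\sigma$ has $C^\theta$ seminorm at most $C\rho^{\mu-\theta}$. Apply Corollary \ref{cor:poly}(i) with $z=(x',0)$, in the cube of side $\ell=2r^\eta/c$ centered at $0$. The error is $C(\rho^{2\mu-2\theta}+r^{\eta N})$. This is at most $Cr^{2\mu-\delta}$ if we first choose $\eta$ small and then $N$ large.
\end{proof}

Let $\Sigma=\{x\in U'':\nabla\Gamma(x)=0\}$.

\begin{prop}\label{prop:expansion}
Let $x_0\in\Sigma$, let $m\ge2$ be an integer, and assume that $\Gamma(x_0+\cdot)-\Gamma(x_0)=O_2(r^m)$ in $Q_r$ for all small $r$. Then there are homogeneous polynomials $P_j$ of degree $j$ such that, for every $\delta\in(2s,1)$ and all small $r$,
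\[
\Gamma(x_0+\cdot)=\Gamma(x_0)+P_m+\dots+P_{2m-1}+O_2(r^{2m-\delta})\qquad\text{in }Q_r .
\]
\end{prop}

\begin{proof}
Combine Lemma \ref{lem:tangential}, for $\xi=x$ and $\mu=m$, with Lemma \ref{lem:campanato}.
\end{proof}

The hypothesis holds with $m=2$ at every point of $\Sigma$, by Proposition \ref{prop:C11}. If it holds with $m$ and $P_m=0$, then it holds with $m+1$, because $2m-\delta>m+1$. We define the \emph{order} of $x_0$ as the first $m$ for which $P_m\ne0$, and we say that the order is infinite if there is no such $m$. By induction, the constants in Proposition \ref{prop:expansion} and the coefficients of the $P_j$ are bounded in terms of $m$ and $\delta$, uniformly over the points of order at least $m$.

\section{The singular set}\label{sect:sing}

Our goal is to split the points of finite order into sets with the following property.

\begin{defn}
A set $E\subset\Sigma$ is \emph{sparse} if, for every $\eta>0$ and all small $r$, it is covered by $C_\eta r^{1-n-\eta}$ sets of diameter at most $C_\eta r$, on each of which the oscillation of $\Gamma$ is at most $C_\eta r^{8-2s-\eta}$.
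\end{defn}

In both proofs below we use Corollary \ref{cor:poly}(ii) with $d=n$, $\M=Cr^{4-\theta}$, $\ell=r^\eta$ and $N\ge8/\eta$. It then gives
\begin{equation}\label{eq:intervals}
Cr^{-n\eta}\ \text{ intervals of length }\ Cr^{8-2\theta}.
\end{equation}
Here $\eta>0$ and $\theta-s>0$ can be taken as small as we like.

\subsection{Points of order at least three}

\begin{prop}\label{prop:order3}
For $3\le m<\infty$, the set of points of order $m$ is a countable union of sparse sets.
\end{prop}

\begin{proof}
At a point of order $m$, the subspace $V=\{e:\p_eP_m\equiv0\}$ has dimension at most $n-1$. Given $j\in\mathbb N$, let $E$ be the set of points of order $m$ at which $\|\p_eP_m\|_{L^\infty(B_1)}\ge|e|/j$ for all $e\perp V$. We show that $E$ is sparse. Constants may depend on $m$ and $j$.

Take orthonormal coordinates $x=(x'',y)$ centered at a point of $E$, with $V=\{x''=0\}$. By Proposition \ref{prop:expansion},
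\begin{equation}\label{eq:expm}
\Gamma=\Gamma(0)+P_m(x'')+O_2(r^{m+1})\qquad\text{in }Q_r .
\end{equation}
Let $x\in E\cap Q_r$, and let $\tilde P_m$ be the leading polynomial at $x$. Comparing the two expansions,
\[
P_m(x+h)-P_m(x)-\tilde P_m(h)=O(r^{m+1})\qquad\text{for }h\in Q_r .
\]
The part of degree $m-1$ in $h$ is $x\cdot\nabla P_m(h)$, and it obeys the same bound. Therefore
\begin{equation}\label{eq:close}
|x''|\le C_2r^2\qquad\text{in }E\cap Q_r .
\end{equation}
By Lemma \ref{lem:cover}, for any fixed $c>0$ the set $E$ is covered by $Cr^{1-n-\eta}$ balls of radius $cr$ centered in $E$.

Consider one of these balls, with coordinates as above. For $c$ small, the family
\[
\Phi_\sigma(x)=x+\chi_r(x)\big(C_2r^2\sigma'',\,cr\sigma_y\big),\qquad\sigma=(\sigma'',\sigma_y)\in Q_1,
\]
is admissible. By \eqref{eq:expm}, we have $\p_{x''}\Gamma=O_1(r^{m-1})$ and $\p_y\Gamma=O_1(r^m)$. So we may take $\M=Cr^{m+1-\theta}\le Cr^{4-\theta}$ in Corollary \ref{cor:poly}. By \eqref{eq:close}, every point of $E\cap B_{cr}$ has the form $\Phi_\sigma(0)$, and then $\sigma$ is a critical point of $\sigma\mapsto\Gamma(\Phi_\sigma(0))$. Hence $\Gamma(E\cap B_{cr})$ is covered as in \eqref{eq:intervals}, and $E$ is sparse.
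\end{proof}

\subsection{Points of order two}
Here the remainder of the expansion has size $r^{4-\delta}$. This is larger than $r^4$, so we have to remove it with a deformation that is only Lipschitz. The construction is a variant of the splitting lemma of singularity theory.

\begin{prop}\label{prop:order2}
The set of points of order two is a countable union of sparse sets.
\end{prop}

\begin{proof}
Fix $\delta\in(2s,1)$ and $\theta\in(s,\frac12)$.

\emph{Step 1. A smooth change of variables.} At a point of order two, choose orthonormal coordinates $(x',\xi)\in\R^k\times\R^{n-k}$ centered at the point, so that
\[
P_2=\tfrac12Ax'\cdot x',\qquad A\text{ symmetric and invertible},\quad k\ge1 .
\]
Write $P_3(x)=P(\xi)+Ax'\cdot q(x)$, where $P(\xi)=P_3(0,\xi)$ and $q$ is homogeneous of degree two. Let $\Theta(x)=(x'-q(x),\xi)$ and $\gamma=\Gamma\circ\Theta$. By Proposition \ref{prop:expansion}, for all small $r$,
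\begin{equation}\label{eq:normal}
\gamma=\gamma(0)+\tfrac12Ax'\cdot x'+P(\xi)+R,\qquad R=O_2(r^{4-\delta})\quad\text{in }Q_r .
\end{equation}
After a rotation we may write $\xi=(x'',y)\in\R^\nu\times\R^{n-k-\nu}$, where the $y$-directions are exactly the directions $e$ for which $\p_eP\equiv0$.

Given $k$, $\nu$ and $j\in\mathbb N$, let $E$ be the set of points with these values of $k$ and $\nu$ at which $\|A^{-1}\|\le j$ and $\|\p_eP\|_{L^\infty(B_1)}\ge|e|/j$ for all $x''$-directions $e$. We show that $E$ is sparse. Constants may depend on $j$.

\emph{Step 2. The size of $E$.} We center the coordinates at a point of $E$. Let $x\in Q_r$ be a critical point of $\gamma$. By \eqref{eq:normal},
\begin{equation}\label{eq:crit}
Ax'=-\nabla_{x'}R(x),\qquad\text{and so}\qquad|x'|\le Cr^{3-\delta}.
\end{equation}
Suppose that in addition $\Theta(x)\in E$. By Proposition \ref{prop:expansion}, $\nabla\gamma$ is differentiable at $x$, and its derivative has rank $k$. On the other hand, \eqref{eq:normal} gives
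\[
D^2\gamma(x)=\begin{pmatrix}A&0\\0&D^2P(\xi)\end{pmatrix}+O(r^{2-\delta}).
\]
The Schur complement of the upper left block must vanish. Hence $|D^2P(\xi)|\le Cr^{2-\delta}$, and so $|x''|\le Cr^{2-\delta}$.

Since $2-\delta>1$ and $\Theta(x)=x+O(|x|^2)$, Lemma \ref{lem:cover} applies. For any fixed $c>0$, the set $E$ is covered by $Cr^{-(n-k-\nu)-\eta}$ sets of the form $\Theta(Q_{cr})$, each one centered at a point of $E$. As $k\ge1$, it now suffices to prove the following.

\smallskip
\emph{Claim.} For some $c>0$, the critical values of $\gamma$ in $Q_{cr}$ are covered by $Cr^{-\nu-n\eta}$ intervals of length $Cr^{8-2\theta}$.
\smallskip

\emph{Step 3. Splitting the remainder.} By \eqref{eq:normal}, $\p_\xi\gamma=O_1(r^2)$. So Lemma \ref{lem:tangential} applies with $\mu=3$. There is $N\ge3$ such that, for all small $r$ and each $x'\in Q_r$, the function $R(x',\cdot)$ is a polynomial of degree at most $N$ plus $O_2(r^{6-\delta})$. For $x'=0$, Lemma \ref{lem:campanato} gives a Taylor expansion of degree five. It has no terms of degree at most three, by \eqref{eq:normal}. Thus $|R(0,\xi)|\le C|\xi|^4$.

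Now fix a small $r$. For each $x'$, let $R_1(x',\cdot)$ be the $L^2(Q_r)$ projection of $R(x',\cdot)$ onto the polynomials in $\xi$ of degree at most $N$. Let $R_2=R-R_1$. The projection commutes with derivatives in $x'$, and all norms on polynomials of degree at most $N$ are equivalent. Therefore, in $Q_r$,
\begin{gather}
r^{|\beta|}\p_\xi^\beta R_1=O_2(r^{4-\delta})\ \text{ for all }\beta,\qquad R_1(0,\cdot)=O_2(r^4),\label{eq:R1}\\
R_2=O_2(r^{4-\delta}),\qquad|R_2|+r|\p_\xi R_2|\le Cr^{6-\delta}.\label{eq:R2}
\end{gather}
Taking difference quotients with step $r^2$ in \eqref{eq:R2}, we also get $|\nabla R_2|\le Cr^{4-\delta}$. Define
\[
Y(x',\xi)=-A^{-1}\int_0^1\nabla_{x'}R_1(\tau x',\xi)\dd\tau .
\]
This is a polynomial in $\xi$, and
\begin{equation}\label{eq:Y}
Ax'\cdot Y=R_1(0,\xi)-R_1(x',\xi),\qquad r^{|\beta|}\p_\xi^\beta Y=O_1(r^{3-\delta})\ \text{ for all }\beta .
\end{equation}
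If $x\in Q_r$ is a critical point of $\gamma$, then \eqref{eq:crit} gives
\[
Ax'=-\nabla_{x'}R_1(0,\xi)+O(r^{4-\delta})+O(r^{3-\delta}r^{2-\delta}).
\]
Since $\delta<1$, for small $r$ it follows that
\begin{equation}\label{eq:located}
|x'-Y(0,\xi)|\le r^3 .
\end{equation}

\emph{Step 4. The deformation.} Let $\tilde\chi\in C_c^\infty((-1,1)^n)$ be equal to $1$ in $Q_{1/2}$. For $\sigma=(\sigma',\sigma'',\sigma_y)\in Q_1$ and a small $c\in(0,\frac18)$, put
\begin{gather*}
h'=r^3\sigma',\qquad h=(r^2\sigma'',\,cr\sigma_y),\qquad\xi_\sigma=\xi+\chi_r(x)h,\\
\Phi_\sigma(x)=\big(x'+\tilde\chi(x/r)\,Y(x',\xi_\sigma)+\chi_r(x)h',\ \xi_\sigma\big).
\end{gather*}
By \eqref{eq:Y}, we have $\Lip(\Phi_\sigma-\id)\le\frac12$ when $c$ and $r$ are small, and the $\sigma$-derivatives of $\Phi_\sigma$ have bounded Lipschitz constants. So the family is admissible, in the sense of Remark \ref{obs:coord}. We claim that
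\begin{equation}\label{eq:defect}
\big[\p_{\sigma_i}(\gamma\circ\Phi_\sigma)\big]_\theta\le Cr^{4-\theta}\qquad\text{for all }i .
\end{equation}

These derivatives are supported in $Q_{r/2}$. There we can write
\[
X:=\Phi_\sigma(x)=(x'+Z,\xi_\sigma),\qquad Z=Y(x',\xi_\sigma)+\chi_rh'=O_1(r^{3-\delta}).
\]
The derivative with respect to $\sigma'$ is $r^3\chi_r\nabla_{x'}\gamma(X)$. Since $\nabla_{x'}\gamma(X)=O_1(r)$, it satisfies \eqref{eq:defect}.

The derivative with respect to $h$, in the direction of a unit vector $e$, is $\chi_rD_e$, where
\[
D_e=\nabla_{x'}\gamma(X)\cdot\p_eY(x',\xi_\sigma)+\p_e\gamma(X).
\]
We insert \eqref{eq:normal}, and we use the identity in \eqref{eq:Y} to rewrite $Ax'\cdot\p_eY$. This gives
\begin{align*}
D_e={}&\p_eP(\xi_\sigma)+\p_eR_1(0,\xi_\sigma)+\big(\p_eR_1(X)-\p_eR_1(x',\xi_\sigma)\big)\\
&+\big(AZ+\nabla_{x'}R(X)\big)\cdot\p_eY(x',\xi_\sigma)+\p_eR_2(X).
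\end{align*}
We estimate the five terms as functions of $x\in Q_{r/2}$.
\begin{itemize}
\item The first is $O_1(r^2)$, and it vanishes if $e$ is a $y$-direction.
\item The second is $O_1(r^3)$, by \eqref{eq:R1}.
\item The third equals $\int_0^1\nabla_{x'}\p_eR_1(x'+\tau Z,\xi_\sigma)\cdot Z\dd\tau$. By \eqref{eq:R1}, it is $O_1(r^{5-2\delta})$, and hence $O_1(r^3)$.
\item The fourth is $O_1(r^{3-\delta})\,O_1(r^{2-\delta})$, and hence $O_1(r^3)$.
\item By \eqref{eq:R2}, the fifth is bounded by $Cr^{5-\delta}$ and has Lipschitz constant at most $Cr^{2-\delta}$. By \eqref{eq:interp}, its product with $\chi_r$ has $C^\theta$ seminorm at most $Cr^{5-\delta-3\theta}$. This is at most $Cr^{3-\theta}$, because $\delta+2\theta<2$.
\end{itemize}
So $[\chi_rD_e]_\theta\le Cr^{3-\theta}$ for the $y$-directions, and $[\chi_rD_e]_\theta\le Cr^{2-\theta}$ for the $x''$-directions. Multiplying by $cr$ and by $r^2$ respectively, we obtain \eqref{eq:defect}.

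\emph{Step 5. Proof of the claim.} Consider the $Cr^{-\nu}$ base points $z=(0,z'',0)$ with $z''\in r^2\mathbb Z^\nu\cap Q_{r/4}$. For each of them,
\[
\Phi_\sigma(z)=\big(Y(0,\xi)+r^3\sigma',\ \xi\big),\qquad\xi=(z''+r^2\sigma'',\,cr\sigma_y).
\]
By \eqref{eq:located}, every critical point of $\gamma$ in $Q_{cr}$ has this form for some $z$ and $\sigma$. Then $\sigma$ is a critical point of $\sigma\mapsto\gamma(\Phi_\sigma(z))$. By \eqref{eq:defect} and Corollary \ref{cor:poly}(ii), the critical values of each of these functions are covered as in \eqref{eq:intervals}. This proves the claim.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:1.2}]
The third assertion is Proposition \ref{prop:smooth}. For the other two, note that the singular points are covered by countably many sets $\Sigma$ as above. By Propositions \ref{prop:order3} and \ref{prop:order2}, each $\Sigma$ is the union of countably many sparse sets and of the set $\Sigma^\infty$ of points of infinite order.

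For every $m$, the set $\Sigma^\infty$ is covered by $Cr^{-n}$ balls of radius $r$ on which $\Gamma$ oscillates by at most $C_mr^m$. Hence $\dim_{\mathcal H}\Gamma(\Sigma^\infty)=0$, and in particular $\Sigma^\infty$ does not meet $\Sigma_t$ for almost every $t$.

Let $E$ be sparse. Then $\Gamma(E)$ is covered by $C_\eta r^{1-n-\eta}$ intervals of length $C_\eta r^{8-2s-\eta}$, one for each set of the covering of $E$. Letting $r\to0$ and then $\eta\to0$, we get
\[
\dim_{\mathcal H}\Gamma(E)\le\frac{n-1}{8-2s},
\]
which proves the first assertion.

Let $N_r(t)$ be the number of these intervals that contain $t$. Then $E\cap\Sigma_t$ is covered by $N_r(t)$ sets of diameter at most $C_\eta r$, and
\[
\int N_r(t)\dd t\le C_\eta r^{9-n-2s-2\eta}.
\]
Let $\beta\ge0$ satisfy $\beta>n-9+2s$, and take $\eta$ small. Then $\sum_r\int r^\beta N_r(t)\dd t<\infty$, where $r$ runs over the small dyadic numbers. So $r^\beta N_r(t)\to0$, and $\mathcal H^\beta(E\cap\Sigma_t)=0$, for almost every $t$. If $n\le8$ we can take $\beta=0$, and then $E\cap\Sigma_t$ is empty. If $n\ge9$, we let $\beta$ decrease to $n-9+2s$ along a sequence. This proves the second assertion.
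\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.1}]
For $n\le8$ and $s<\frac12$ we have $n-1<8-2s$. By Theorem \ref{thm:1.2}, the set $S$ has measure zero. For $t\notin S$ all free boundary points at time $t$ are regular, and Proposition \ref{prop:smooth} applies at each of them.
\end{proof}

\appendix
\section{Smooth dependence for the linear problem}\label{sect:app}

Here we prove the estimate used in Step 1 of Proposition \ref{prop:key}, whose notation we keep. The Jacobian $J_\sigma$ is only bounded, so the usual energy estimate does not control derivatives in $\sigma$. We use instead half derivatives in time, an idea that goes back to Lions and Kaplan \cite{Kap66}. Since the domain grows with time, the one-sided half derivative preserves the Dirichlet condition.

\begin{lem}\label{lem:linear}
Let $\Phi_\sigma$ be admissible. Let $F_\sigma\in L^\infty(\Omega)$ depend smoothly on $\sigma$, with $\|\p_\sigma^\beta F_\sigma\|_{L^\infty}\le C_\beta$ for all $\beta$. Let $W_\sigma$ solve
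\[
(\p_t+L_\sigma^\kappa)W_\sigma=F_\sigma\quad\text{in }\Omega,\qquad W_\sigma=0\quad\text{outside }\Omega .
\]
Then $\sigma\mapsto W_\sigma(\cdot,t)\in L^2(U)$ is smooth, and $\|\p_\sigma^\beta W_\sigma(\cdot,t)\|_{L^2}\le C'_\beta$, with constants independent of $t\in[t_-,t_+]$ and of $\kappa\in(0,1)$.
\end{lem}

\begin{proof}
We regard elements of $L^2(U)$ as functions on $\R^n$ that vanish outside $U$. Define
\[
\E_\sigma(g,g')=\frac12\iint_{|x-y|>\kappa}\big(g(x)-g(y)\big)\overline{\big(g'(x)-g'(y)\big)}\,J_\sigma(x)K_\sigma(x,y)\dd x\dd y .
\]
Since $K$ is even, the kernel is symmetric, and $\E_\sigma(g,g')=\langle J_\sigma L^\kappa_\sigma g,g'\rangle$. Let $\E(g)$ be the corresponding quadratic form with kernel $|x-y|^{-n-2s}$, also restricted to $|x-y|>\kappa$. By \eqref{eq:Ksigma},
\begin{equation}\label{eq:forms}
\E_\sigma(g,g)\ge c\,\E(g),\qquad|\p_\sigma^\beta\E_\sigma(g,g')|\le C_\beta\,\E(g)^{1/2}\E(g')^{1/2},\qquad\|g\|_{L^2}^2\le C\E(g).
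\end{equation}
The last inequality follows by keeping only the pairs with $x\in U$, $y\notin U$ and $|x-y|>1$.

Let $\Omega^\infty=\{x\in U,\ t>\Gamma(x)\}$, and extend $F_\sigma$ by zero. We extend $W_\sigma$ to all $t\in\R$ by solving
\[
\p_tW_\sigma=\mathbf 1_{\Omega^\infty}\,(F_\sigma-L^\kappa_\sigma W_\sigma),\qquad W_\sigma=0\quad\text{for }t\le t_- .
\]
For fixed $\kappa$, this is a linear ordinary differential equation in $L^2(U)$ whose coefficients are bounded and smooth in $\sigma$. For $t>t_+$ it is autonomous and homogeneous, and by \eqref{eq:forms} its solutions decay exponentially. Hence $\sigma\mapsto W_\sigma$ is smooth with values in
\[
\mathcal X=\big\{Z\in H^1(\R;L^2(U)):Z=0\text{ outside }\Omega^\infty\big\}.
\]
It remains to find bounds that do not depend on $\kappa$.

For $Z\in\mathcal X$, let
\[
D^{1/2}Z(t)=\frac1{2\sqrt\pi}\int_0^\infty\frac{Z(t)-Z(t-\tau)}{\tau^{3/2}}\dd\tau .
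\]
This operator has Fourier symbol $(i\omega)^{1/2}$. The function $D^{1/2}Z$ belongs to $L^2$, and it vanishes outside $\Omega^\infty$ because it depends only on the past values of $Z$. Testing the equation with $J_\sigma D^{1/2}Z$, we obtain
\begin{equation}\label{eq:weak}
\mathcal Q_\sigma(W_\sigma,Z)=\int_\R\langle J_\sigma F_\sigma,D^{1/2}Z\rangle\dd t\qquad\text{for all }Z\in\mathcal X,
\end{equation}
where
\[
\mathcal Q_\sigma(W,Z)=\int_\R\Big(\langle J_\sigma\p_tW,D^{1/2}Z\rangle+\E_\sigma(W,D^{1/2}Z)\Big)\dd t .
\]
Denote by $\hat Z$ the Fourier transform in time, and set
\[
\|Z\|_*^2=\int_\R\Big(|\omega|^{3/2}\|\hat Z(\omega)\|_{L^2}^2+|\omega|^{1/2}\E(\hat Z(\omega))\Big)\dd\omega .
\]
Neither $J_\sigma$ nor $\E_\sigma$ depends on time. The symbols $i\omega\,\overline{(i\omega)^{1/2}}$ and $\overline{(i\omega)^{1/2}}$ have real parts $|\omega|^{3/2}/\sqrt2$ and $|\omega|^{1/2}/\sqrt2$. So Plancherel's theorem and \eqref{eq:forms} give, for real $W,Z\in\mathcal X$,
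\[
\mathcal Q_\sigma(Z,Z)\ge c\|Z\|_*^2,\qquad|(\p_\sigma^\beta\mathcal Q_\sigma)(W,Z)|\le C_\beta\|W\|_*\|Z\|_*,\qquad\|D^{1/2}Z\|_{L^2}\le C\|Z\|_* .
\]
We differentiate \eqref{eq:weak} in $\sigma$ with $Z$ fixed, and then take $Z=\p_\sigma^\beta W_\sigma$. This yields
\[
\|\p_\sigma^\beta W_\sigma\|_*\le C_\beta\Big(1+\sum_{|\beta'|<|\beta|}\|\p_\sigma^{\beta'}W_\sigma\|_*\Big),
\]
and by induction $\|\p_\sigma^\beta W_\sigma\|_*\le C_\beta$. Finally, $(|\omega|^{3/2}+|\omega|^{1/2})^{-1}$ is integrable on $\R$. Therefore
\[
\sup_t\|Z(t)\|_{L^2}\le C\int_\R\|\hat Z(\omega)\|_{L^2}\dd\omega\le C\|Z\|_* ,
\]
and the lemma follows.
\end{proof}

\end{document}
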